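\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\rd}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\vskip.5em\noindent{\bf #1}}

\begin{document}

\title[Soliton resolution on the hyperbolic plane]{Soliton resolution for equivariant wave maps from the hyperbolic plane into generic surfaces}
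\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study co-rotational wave maps from $\Hp^2$ into surfaces of revolution. Lawrie, Oh and Shahshahani conjectured that, when the target is $\Hp^2$, every finite energy solution scatters to the harmonic map with the same endpoint, and they proved this for a bounded range of endpoints. We prove the full statement, for all endpoints and all energies, for a residual set of convex targets. These include negatively curved surfaces arbitrarily close to $\Hp^2$. For a generic target of any shape, compact or not, and for endpoints that are not poles or geodesic circles, every global solution converges locally away from the origin to a harmonic map. On a generic sphere this gives a threshold theorem, and it forces bubbling in the classes that contain no harmonic map. We do not decide the conjecture for the target $\Hp^2$ itself.
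\end{abstract}

\maketitle

\section{Introduction}

This article concerns the long time behavior of equivariant wave maps $U:\R\times\Hp^2\to\NN$ of arbitrary finite energy, where $\NN$ is a surface of revolution with metric $d\psi^2+g^2(\psi)\,d\omega^2$. In geodesic polar coordinates a co-rotational map has the form $U(t,r,\omega)=(\psi(t,r),\omega)$, and it is a wave map if
\begin{equation}\label{wm}
\psi_{tt}-\psi_{rr}-\coth r\,\psi_r+\frac{f(\psi)}{s^2}=0,\qquad f:=gg',\quad s:=\sinh r.
\end{equation}
The energy $\E=\E_0^\infty$ is conserved, where $\vec\psi=(\psi,\psi_t)$ and
\[
\E_a^b(\vec\psi):=\frac12\int_a^b\Big(\psi_t^2+\psi_r^2+\frac{g^2(\psi)}{s^2}\Big)s\,dr .
\]
We normalize $\psi(t,0)=0$. The \emph{endpoint} $\al=\psi(t,\infty)$ is conserved and may be any real number. We say that $\psi$ \emph{scatters} to a stationary solution $Q$ if
\[
\|\vec\psi(t)-(Q,0)-\vec\varphi_L(t)\|_{\HH_0}\to0,\qquad
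\|\vec\varphi\|_{\HH_0}^2:=\int_0^\infty\Big(\varphi_t^2+\varphi_r^2+\frac{\varphi^2}{s^2}\Big)s\,dr,
\]
for some solution $\varphi_L$ of $\varphi_{tt}-\varphi_{rr}-\coth r\,\varphi_r+s^{-2}\varphi=0$.

The model was introduced by Lawrie, Oh and Shahshahani \cite{LOS1,LOS4}. For $\NN=\Hp^2$ they found one harmonic map for each endpoint and proved its asymptotic stability; see Li \cite{Li} for perturbations without symmetry. For the round sphere they showed that the linearized operator can have an eigenvalue in the spectral gap $(0,\frac14)$, so that even small perturbations need not disperse by a linear mechanism. For large data they proposed the following in \cite{LOS}.

\begin{conj}[Soliton resolution]\label{conj}
Let $g=\sinh$. Every finite energy solution of \eqref{wm} is global, and scatters as $t\to\pm\infty$ to the harmonic map with the same endpoint.
\end{conj}

They proved it for $|\tanh(\al/2)|\le0.57716$. The restriction comes from the sign of a Morawetz identity. Soliton resolution is known for equivariant wave maps on $\R^2$ \cite{DKMM,JL}, outside a ball \cite{KLLS} and on a wormhole \cite{Rod}. In those problems radiation travels at the speed of light. On $\Hp^2$ it disperses like a Klein--Gordon wave, and one has to exclude \emph{breathers}: localized solutions of any size which oscillate forever without radiating.

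We exclude them for generic targets. Let $\G$ be either of the following two spaces of smooth odd functions with $g'(0)=1$.
\begin{itemize}
\item \emph{Noncompact targets:} $g>0$ on $(0,\infty)$ and $\int_0^\infty g=\infty$. We set $\Gamma:=\{z\mapsto\pm z\}$.
\item \emph{Compact targets:} $g$ is $2\pi$-periodic, $g>0$ on $(0,\pi)$ and $g'(\pi)=-1$. We set $\Gamma:=\{z\mapsto\pm z+2\pi j: j\in\mathbb Z\}$.
\end{itemize}
The function $g^2$ is $\Gamma$-invariant. The zeros of $g$ are called \emph{poles}. We give $\G$ the Whitney $C^\infty$ topology, in which it is a Baire space \cite[Chapter 2, Theorem 4.4]{Hir}. In particular, residual subsets of $\G$ are dense.

\begin{thm}\label{t:main}
There is a residual set $\RR$ of noncompact targets such that the conclusion of Conjecture~\ref{conj} holds for every $g\in\RR$ with $g'>0$. That is, every finite energy solution of \eqref{wm}, with any endpoint, is global and scatters as $t\to\pm\infty$ to the unique harmonic map with that endpoint.
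\end{thm}

The convexity condition $g'>0$ is open, and it holds for every target of nonpositive curvature. Thus the theorem applies to targets whose curvature is uniformly as close to $-1$ as we please.

To state the result for general targets we need two notions. We say that $\psi$ \emph{bubbles} at $T_+\le\infty$ if, for some $t_n\to T_+$ and $\mu_n\to0$, the functions $\psi(t_n+\mu_nt,\mu_nr)$ converge locally uniformly on $(-1,1)\times(0,\infty)$ to a nonconstant finite energy harmonic map $\R^2\to\NN$. Such a map solves $rW'=\pm g(W)$ and joins two poles, so it exists only if $\NN$ is compact. By Struwe's theorem \cite{Str}, in the form \cite[Proposition 2.1]{LOS}, a solution that blows up in finite time bubbles at that time. Next, for a harmonic map $Q$ we consider the condition that for some $c_0>0$
\begin{equation}\label{spec}
\int_0^\infty|y'|^2+V_Q|y|^2\,dr\ge c_0\int_0^\infty|y'|^2\,dr\quad\text{for all }y\in H^1_0(0,\infty),
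\end{equation}
where $V_Q:=s^{-2}(f'(Q)-\frac14)$. It expresses the absence of gap eigenvalues and of a threshold resonance. It holds if $g'\ge0$ on the range of $Q$ (Lemma~\ref{l:convex}).

\begin{thm}\label{t:gen}
In both spaces $\G$ there is a residual set $\RR$ with the following property. Let $g\in\RR$, and let $\psi$ be a finite energy solution on $[0,\infty)$ whose endpoint satisfies $f(\al)\ne0$. Then there is a harmonic map $Q$ with endpoint $\al$ such that
\begin{equation}\label{locconv}
\vec\psi(t)\to(Q,0)\quad\text{in }H^1\times L^2([r_0,R])\text{ as }t\to\infty,\quad\text{for all }0<r_0<R<\infty .
\end{equation}
If $\psi$ does not bubble at $T_+=\infty$, then $Q(0)=0$, $\psi(t)\to Q$ uniformly, and $\vec\psi(t)-(Q,0)\to0$ in $\HH_0(r\le R)$ for every $R$. If in addition $Q$ satisfies \eqref{spec}, then $\psi$ scatters to $Q$.
\end{thm}

\begin{cor}\label{c:sphere}
Let $g\in\RR$ be a compact target, and let $\psi$ be a finite energy solution with $f(\al)\ne0$.
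\begin{enumerate}
\item If $0<\al<\pi$ and $\E(\vec\psi)<\int_0^\pi g+\int_\al^\pi g$, then $\psi$ is global. It converges, uniformly and in local energy, to the harmonic map joining $0$ to $\al$, and it scatters to this map if \eqref{spec} holds.
\item If $\al>\pi$, then $\psi$ bubbles in finite or infinite time.
\end{enumerate}
\end{cor}

\begin{rem}
The set $\RR$ comes from a category argument, and we cannot tell whether it contains $\sinh$ or $\sin$. We therefore do not prove Conjecture~\ref{conj} as originally stated. Sections~\ref{s:nonrad} and~\ref{s:scat} apply to every target, and reduce the conjecture to the nonexistence of breathers.
\end{rem}

\begin{rem}
Global attraction to stationary states for generic Hamiltonian wave equations is conjectured in \cite{KK}. For small solutions, generic decay is known through the Fermi golden rule \cite{SW,BC}. The instability of breathers under changes of the nonlinearity is known near the sine-Gordon equation \cite{BMW,Den} and at small amplitude \cite{GGSZ}. Here the solutions are neither small nor periodic, and no Fermi golden rule is assumed. In particular, the convergence in Corollary~\ref{c:sphere}(1) holds even if there is a gap eigenvalue.
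\end{rem}

\subsection{Outline of the paper}
In Section~\ref{s:nonrad} we show that time translates of a global solution converge to \emph{nonradiating} solutions, whose far field has time spectrum in $[-\frac12,\frac12]$. This point of view is that of Komech and Komech \cite{KoKo}. We prove that nonradiating solutions are smooth, and that they oscillate along every outgoing light ray unless they are stationary.

Section~\ref{s:rig} contains the main argument. Because of the oscillation, some level curve $\{\psi=z\}$ touches a light cone from the inside. We perturb the target by a nearly singular term at the level $z$. If the solution survived the perturbation, the tangency would emit a nearly singular wave, which a nonradiating solution cannot carry. A test function that is positive along the cone shows that no other tangency at the same level can cancel this wave. A category argument then shows that for generic $g$ all nonradiating solutions with $f(\al)\neq0$ are stationary.

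In Section~\ref{s:scat} we treat concentration at the origin and pass from local convergence to scattering.

\section{Nonradiating solutions}\label{s:nonrad}

In this section $g\in\G$ is arbitrary. We write $L=\rd_t+\rd_r$, $\Lb=\rd_t-\rd_r$ and $\rd=(\rd_t,\rd_r)$.

Multiplying \eqref{wm} by $s(As\psi_r+b)$, where $A=A(r)$ and $b=b(\psi)$, gives
\begin{equation}\label{mult}
\begin{split}
&\rd_t\big[s\psi_t(As\psi_r+b)\big]-\tfrac12\rd_r\big[A(s^2\psi_t^2+s^2\psi_r^2-g^2)+2sb\psi_r\big]\\
&\qquad+\tfrac12(As^2)'\psi_t^2+\tfrac12A'(s^2\psi_r^2-g^2)+sb'(\psi_r^2-\psi_t^2)+s^{-1}bf=0 .
\end{split}
\end{equation}
For $r>0$ we are dealing with a semilinear equation in $1+1$ dimensions, so such identities hold for finite energy solutions. Whenever we integrate them up to $r=0$ or $r=\infty$, the flux vanishes along a sequence of radii because the energy is finite.

\subsection{Reduction to a Klein--Gordon equation}
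Since $\int|g(\psi)\psi_r|\,dr\le\E$, a finite energy solution is bounded. Let $\phi:=s^{1/2}(\psi-\al)$. By the Cauchy--Schwarz and Poincar\'e inequalities, for each $r_0>0$
\begin{equation}\label{apriori}
|\psi-\al|\le Ce^{-r/2},\qquad \int_{r_0}^\infty\phi^2+|\rd\phi|^2\,dr\le C,
\end{equation}
uniformly in time. Equation \eqref{wm} becomes
\begin{equation}\label{kg}
\phi_{tt}-\phi_{rr}+\tfrac14\phi=-N,\qquad N:=s^{-3/2}\big(f(\psi)-\tfrac14(\psi-\al)\big).
\end{equation}
We solve this equation inward from $r=\infty$, treating $r$ as the time variable. With $I_0$ the modified Bessel function, set
\[
\phi^1(t,r):=\frac12\int_0^\infty\!\!\int_{-\sigma}^\sigma I_0\big(\tfrac12\sqrt{\sigma^2-\tau^2}\big)N(t+\tau,r+\sigma)\,d\tau\,d\sigma .
\]
The kernel is positive and its integral in $\tau$ is $2\sinh(\sigma/2)$. Hence $\phi^1$ is well defined, solves \eqref{kg} with the same $N$, and satisfies
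\begin{equation}\label{ray}
(\rd_r\pm\rd_t)\phi^1(t,r)=-\int_0^\infty\big(\tfrac14\phi^1+N\big)(t\mp\sigma,r+\sigma)\,d\sigma .
\end{equation}
In particular,
\begin{equation}\label{phi1}
\sup_{r\ge r_0}e^{3r/2}\big(|\phi^1|+|\rd\phi^1|\big)\le C\sup_{r\ge r_0}e^{3r/2}|N| .
\end{equation}
The \emph{far field} $\phi^0:=\phi-\phi^1$ solves $L\Lb\phi^0=-\frac14\phi^0$.

\begin{defn}
A \emph{nonradiating solution} with endpoint $\al$ is a bounded continuous solution $\psi$ of \eqref{wm} on $\R\times(0,\infty)$, with bounded energy and $\psi(t,\infty)=\al$, such that for each $r$ the Fourier transform of $\phi^0(\cdot,r)$ is supported in $[-\frac12,\frac12]$. No condition is imposed at $r=0$.
\end{defn}

\begin{prop}\label{p:limit}
Let $\psi$ be a finite energy solution on $[0,\infty)$ and let $t_n\to\infty$. Along a subsequence, $\psi(t_n+\cdot,\cdot)$ converges locally uniformly to a nonradiating solution $\psi_\infty$ with the same endpoint, and $\vec\psi(t_n)\to\vec\psi_\infty(0)$ in $H^1\times L^2([r_0,R])$ for all $0<r_0<R$.
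\end{prop}

\begin{proof}
The translates are bounded in $C^{1/2}_\loc$, so a subsequence converges to a bounded solution $\psi_\infty$ with bounded energy and endpoint $\al$.

Define $\phi^1$ and $\phi^0$ after extending $N$ by zero to $t<0$. Fix $r_0>0$. Cut off the data of $\phi^0$ in $r<r_0$ and solve the free equation backward in time. This extends $\phi^0$ to a solution $y$ of $L\Lb y=-\frac14y$ on $\R\times(r_0,\infty)$. By \eqref{apriori} and \eqref{phi1}, $Y:=(y,y_t,y_r)$ satisfies $\sup_t\int_{r_0}^\infty|Y|^2dr<\infty$.

Let $\Pi$ be a Fourier multiplier in $t$ with a smooth symbol that vanishes near $[-\frac12,\frac12]$ and equals $1$ for $|\omega|\ge1$. On the Fourier side $y_{rr}=-k^2y$, with $k=\sqrt{\omega^2-1/4}$ real on the support of $\Pi$. Therefore
\[
\Pi Y(\cdot,r)=M_\sigma(D_t)Y(\cdot,r+\sigma),\qquad |M_\sigma|\le C,\quad|\rd_\omega M_\sigma|\le C(1+\sigma).
\]
Let $\zeta_T=(1+t^2/T^2)^{-1/2}$ with $T\ge1$. The dual of $L^2(\zeta_T^2dt)$ has the squared norm $\|\hat h\|_2^2+T^{-2}\|\hat h'\|_2^2$. So $M_\sigma(D_t)$ is bounded on $L^2(\zeta_T^2dt)$, uniformly for $0\le\sigma\le T$. Averaging in $\sigma$,
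\[
\int\zeta_T^2|\Pi Y(t,r)|^2dt\le\frac CT\int\zeta_T^2\int_{r_0}^\infty|Y|^2\,dr'\,dt\le C .
\]
Letting $T\to\infty$ we get $\Pi Y\in L^2(\R\times[r_0,R])$. Hence $\Pi Y(t_n+\cdot)\to0$ in $L^2_\loc$.

By dominated convergence and \eqref{ray}, the translates of $\phi^1$ and $\rd\phi^1$ converge boundedly to $\phi^1_\infty$ and $\rd\phi^1_\infty$. So the translates of $y$ converge boundedly to $\phi_\infty^0$. The operator $1-\Pi$ is convolution with a Schwartz function. Using the equation, all derivatives of $(1-\Pi)y$ are bounded, and its translates converge in $C^1_\loc$ to $(1-\Pi)\phi^0_\infty$. We conclude that $\Pi\phi^0_\infty=0$ for every such $\Pi$, and that $\psi(t_n+\cdot)\to\psi_\infty$ in $H^1_\loc(\R\times(0,\infty))$. The local energy inequality for the difference, averaged over the initial time, gives the convergence at $t=0$.
\end{proof}

\subsection{Regularity}
It will be essential that we control $m+1$ derivatives of $\psi$ by only $m$ derivatives of $f$.

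\begin{lem}\label{l:far}
Let $\psi$ be nonradiating, with $|\psi|\le n$ and $\E\le n$. Then $\psi$ is smooth. In the region $r\ge r_0>0$ every derivative of $\phi^0$ is bounded in terms of its order, $n$, $r_0$ and $\sup_{[-n,n]}|f|$, and
\[
\|\psi\|_{C^{m+1}}\le C,\qquad|\rd_t^j\phi^1|+|\rd\rd_t^j\phi^1|\le Ce^{-3r/2}\quad(0\le j\le m).
\]
Here $C$ depends only on $n$, $m$, $r_0$ and a bound for $\|f\|_{C^m[-n,n]}$.
\end{lem}

\begin{proof}
The function $\phi^0$ is bounded by \eqref{apriori} and \eqref{phi1}. Bernstein's inequality bounds its $t$-derivatives, and the equation bounds the others. Suppose that $\rd_t^i\psi$ is bounded for $i\le j$, where $j\le m$. Then $|\rd_t^jN|\le Ce^{-3r/2}$, so \eqref{phi1} bounds $\rd_t^j\phi^1$ and $\rd\rd_t^j\phi^1$, and hence $\rd\rd_t^j\psi$. We conclude by induction, using \eqref{wm} for the higher $r$-derivatives.
\end{proof}

\begin{defn}
Let $\A_n(g)$ be the set of nonradiating solutions with $|\psi|\le n$ and $\E\le n$ for which the following holds. There is an interval $J\subset[-n,n]$, containing a pole $\ell$ and the values of $\psi$ on $\{|t|\le\frac1n,\ r\le\frac1n\}$, such that $|f'-1|\le\frac14$ on $J$.
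\end{defn}

\begin{lem}\label{l:origin}
Let $\psi\in\A_n(g)$ and $m\ge7$. For $|t|\le\frac1{2n}$ and $r\le\frac1n$,
\[
|\rd_t^j(\psi-\ell)|\le Cr^{3/4}\ \ (j\le m-3),\qquad|\rd_t^j\psi|\le C\ \ (j\le m),\qquad|\rd\rd_t^m\psi|\le\frac Cr .
\]
Here $C$ depends only on $n$, $m$ and a bound for $\|f\|_{C^m[-n,n]}$.
\end{lem}

\begin{proof}
Since $f$ is odd about $\ell$, we may assume $\ell=0$. Write $f(z)=z+f_1(z)$. On $J$ we have $|f_1'|\le\frac14$, $f_1''=O(z)$, $f_1'=O(z^2)$ and $g^2\ge\frac34z^2$. In this proof $0<r<\frac1n$, and $L^2$ refers to the measure $s\,dr\,dt$. Let $\HH\subset L^\infty$ be the space with squared norm $\int_0^{1/n}(y_r^2+s^{-2}y^2)s\,dr$. For an interval $I\subset[-\frac1n,\frac1n]$ let
\[
\|y\|_I^2:=\int_I\int_0^{1/n}e[y]\,s\,dr\,dt,\qquad e[y]:=|\rd y|^2+s^{-2}y^2 .
\]

\step{Step 1: A linear estimate.}
Suppose that $y$ is smooth for $r>0$, that $\|y\|_I<\infty$, and that
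\[
y_{tt}-y_{rr}-\coth r\,y_r+s^{-2}y=s^{-2}F,\qquad|F|\le\tfrac14|y|+G .
\]
We claim that for $I'\Subset I$ there are $d>0$ and $C$, independent of $y$, such that
\begin{equation}\label{lin}
\|y\|_{I'}\le CK,\qquad K:=\|y\|_{C^1(I\times[d,1/n])}+\|G/s\|_{L^2}.
\end{equation}
Choose $I'\Subset I''\Subset I$ and $d$ with $I_r:=I''+[-r,r]\subset I$ for $r\le d$. The quantity $X(r)=\int_{I_r}e[y]\,dt$ satisfies
\[
X'\ge-\frac MrX-\frac1{r^3}\int_IG^2dt
\]
for an absolute integer $M\ge2$, because the terms at the ends of $I_r$ are nonnegative. Hence $r^MX(r)\le CK^2$.

Now use the multiplier in \eqref{mult} with $A=1$, $b=y/2$ and $g(y)=y$. The terms that are not in divergence form are
\[
s\Big[(\cosh r-\tfrac12)y_t^2+\tfrac12y_r^2+\frac{y^2}{2s^2}-\frac Fs\Big(y_r+\frac y{2s}\Big)\Big]\ge s\Big[\frac18e[y]-C\frac{G^2}{s^2}\Big].
\]
Integrate against $\zeta(t)^M$, where $0\le\zeta\in C_c^\infty(I'')$ equals $1$ on $I'$. The flux at $r=\frac1n$ is $O(K^2)$. By Young's inequality, the term containing $\zeta'$ is at most
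\[
Cr\zeta^{M-1}e[y]\,s\le\tfrac1{16}\zeta^Me[y]\,s+Cr^Me[y]\,s .
\]
The last term has integral $O(K^2)$, and \eqref{lin} follows.

\step{Step 2: Time derivatives.}
We show that $\|\rd_t^j\psi\|_I\le C$ for $j\le m$, shrinking $I$ a little at each use of \eqref{lin}. The $C^1$ norm in $K$ is always controlled by Lemma~\ref{l:far}. Let $D_h$ be the difference quotient in $t$. For $j=1$ we apply \eqref{lin} to $D_h\psi$, with $G=0$. Thus $\psi$ is bounded in $H^1(I;\HH)\subset C^{1/2}(I;L^\infty)$.

Next apply \eqref{lin} to $\psi(t+h)-2\psi(t)+\psi(t-h)$, with $G=C\sum_\pm|\psi(t\pm h)-\psi(t)|^2$. Here $K\le Ch^{3/2}$. So $\psi$ is bounded in $B^{3/2}_{2,\infty}(I;\HH)\subset H^{5/4}(I;\HH)$, and $\psi_t$ is bounded in $L^4(I;\HH)$. We can now apply \eqref{lin} to $D_h\psi_t$, with $G=C|D_h\psi||\psi_t|$. This gives the case $j=2$.

For $3\le j\le m$ take $y=D_h\rd_t^{j-1}\psi$. Then $G$ is a sum of products of at least two time derivatives of $\psi$, translated or averaged, whose orders add up to $j$. The highest factor is bounded in $L^2(I;\HH)$ by induction. The others have order at most $j-2$, so they are bounded in $H^1(I;\HH)\subset L^\infty$. This closes the induction. In particular $|\rd_t^j\psi|\le C$ for $j\le m-1$.

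\step{Step 3: Pointwise bounds.}
Let $y=\rd_t^j\psi$ with $j\le m-3$, and assume the bound $Cr^{3/4}$ for the lower orders. At each time $y$ vanishes at $r=0$, and
\[
-y_{rr}-\coth r\,y_r+s^{-2}Vy=O(r^{-1/2}),\qquad V\ge\tfrac34 .
\]
Here $V=f'(\psi)$, or $V=f(\psi)/\psi$ if $j=0$. The operator on the left maps $\tanh^{3/4}(r/2)$ to $s^{-2}(V-\frac9{16})\tanh^{3/4}(r/2)\ge cr^{-5/4}$. The maximum principle gives $|y|\le Cr^{3/4}$.

Finally let $y=\rd_t^m\psi$. In each term of $\rd_t^mf_1(\psi)$, all factors but one have order at most $m/2\le m-3$. As $f_1$ vanishes to third order, $|\rd_t^mf_1(\psi)|\le Cr^{3/2}(1+|y|)$. Thus the source $s^{-2}\rd_t^mf_1(\psi)$ is bounded in $L^2$. The energy inequality and Step 2 then bound $y$ in $L^\infty(I;\HH)$. There is no flux at $r=0$, since $\|y_t\|_I$ is finite by Step 2 with $m+1$ in place of $m$. Consequently $|\rd_t^mN|\le Cr^{-3/2}$. Integrating $\rd_t^m$ of \eqref{kg} along light rays from a fixed small radius gives $|\rd\rd_t^m\phi|\le Cr^{-1/2}$, and hence the last bound.
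\end{proof}

\subsection{Oscillation along light rays}
The next proof is modeled on Landau's theorem that the Laplace transform of a nonnegative function is singular at its abscissa of convergence.

\begin{lem}\label{l:osc}
Let $\psi$ be nonradiating and not stationary, and let $\Xi(r):=s^{1/2}(\Lb\psi)(r,r)$. Then $e^{r/2}\Xi(r)$ is unbounded above and below as $r\to\infty$.
\end{lem}

\begin{proof}
Suppose not, and fix $\rho>0$. By Lemma~\ref{l:far}, $\Xi=(\Lb+\frac12)\phi^0+O(e^{-3r/2})$. So for a suitable sign and constant $C$, the function
\[
\xi:=\pm(\Lb+\tfrac12)\phi^0+Ce^{-r/2}
\]
is nonnegative on the ray $t=r\ge\rho$. It solves $L\Lb\xi=-\frac14\xi$ and has time spectrum in $[-\frac12,\frac12]$, and $\xi,\xi_r$ are bounded for $r\ge\rho$.

On the pair $(\xi,\xi_r)$ the operators $L$ and $\Lb$ act as matrix Fourier multipliers in $t$. Their symbols are polynomials with eigenvalues $i\omega\pm\sqrt{1/4-\omega^2}$, which have modulus $\frac12$ for $|\omega|\le\frac12$. The $j$-th powers of the symbols are therefore $O((\frac12+\e)^j)$ in a complex neighborhood of this interval. By Cauchy's estimates the same bound holds in $C^2$ after a smooth cutoff. Thus
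\begin{equation}\label{type}
|L^j\xi|+|\Lb^j\xi|\le C_\e(\tfrac12+\e)^j\qquad(r\ge\rho,\ \e>0).
\end{equation}

Let $h_j(x)=(\Lb^j\xi)(\rho+x,\rho+x)$ for $x\ge0$. These functions are bounded, $h_0\ge0$, and $h_{j+1}'=-\frac14h_j$. If $h_j\ge0$, then $h_{j+1}$ decreases to a limit, which is zero because $h_{j+2}$ is bounded. Hence $h_{j+1}(x)=\frac14\int_x^\infty h_j\ge0$ for all $j$, and
\[
h_{j+1}(0)=4^{-j-1}\int_0^\infty\frac{x^j}{j!}h_0(x)\,dx .
\]
By \eqref{type}, the transform $B(p)=\int_0^\infty e^{-px}h_0(x)\,dx$ converges for $\operatorname{Re}p>-\frac12$. Also by \eqref{type}, it extends to $|p|>\frac12$ as the series $\sum_jh_0^{(j)}(0)p^{-j-1}$. So its only singularity is $p=-\frac12$. Integrating over any small circle around this point,
\[
h_j(x)=\frac1{2\pi i}\oint(-4p)^{-j}e^{px}B(p)\,dp .
\]
Taylor's formula along $\Lb$ now gives
\[
\xi(\rho+2x,\rho)=\sum_j\frac{x^j}{j!}h_j(x)=\frac1{2\pi i}\oint e^{(p-\frac1{4p})x}B(p)\,dp .
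\]
The exponent vanishes at $p=-\frac12$. Thus $\xi(\cdot,\rho)$ is an entire function of exponential type zero. It is bounded on $\R$, so it is constant.

As $\rho$ was arbitrary, $v=\rd_t\phi^0$ satisfies $\Lb v=-\frac12v$. The equation gives $Lv=\frac12v$, so $v_r=\frac12v$. Since $v$ is bounded as $r\to\infty$, it vanishes. Therefore $\phi_t=\phi^1_t$, and $a(r)=\sup_t|\phi_t(t,r)|$ satisfies $a(r)\le C_\rho\int_r^\infty e^{-3r'/2}a(r')\,dr'$ for $r\ge\rho$. By Gronwall's inequality $a=0$, so $\psi$ is stationary. This is a contradiction.
\end{proof}

\section{Rigidity for generic targets}\label{s:rig}

The goal of this section is the following statement.

\begin{prop}\label{p:rig}
There is a residual set $\RR\subset\G$ such that, for $g\in\RR$, every nonradiating solution with $f(\al)\ne0$ is stationary.
\end{prop}

\subsection{Choice of a light cone and a level}
A perturbation of the target at a level $z$ is repeated at all levels in the orbit $\Gamma z$. We therefore look for a cone that is tangent to the level $z$ and transversal to the rest of the orbit.

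\begin{lem}\label{l:cone}
Let $\psi$ be nonradiating and not stationary, with $f(\al)>0$. After a translation in time, $\psi\in\A_n(g)$ for some $n$, and there are $z\in\R$ and $0<r_-<r_+$ with the following properties, where $y_\pm(r):=\psi(\pm r,r)$.
\begin{enumerate}
\item The orbit $\Gamma z$ contains neither $\al$ nor a pole.
\item No point of $\Gamma z\setminus\{z\}$ is a critical value of $y_+$ or $y_-$.
\item $\Lb\psi(r,r)>0$ on $[r_-,r_+]$, and $z=\max_{[r_-,r_+]}y_+>y_+(r_\pm)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\e_0>0$ such that $|f'-1|\le\frac14$ within distance $\e_0$ of the poles. At each time $\psi(t,r)$ tends to a pole as $r\to0$, since the energy is finite. So the closed sets $\{t:\sup_{r\le1/j}|\psi(t,r)-\ell|\le\e_0\}$, for $j\ge1$ and $\ell$ a pole, cover $\R$. By Baire's theorem one of them contains an open interval. By Sard's theorem this interval contains a number that is a regular value of both $t-r$ and $t+r$ on each of the curves
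\[
\{\psi=\al',\ \rd\psi\ne0\}\ \ (\al'\in\Gamma\al),\qquad\{L\psi=0,\ \rd L\psi\ne0\},\qquad\{\Lb\psi=0,\ \rd\Lb\psi\ne0\}.
\]
Translate time so that this number is $0$. Then $\psi\in\A_n(g)$ for large $n$.

Consider a critical point of $y_\pm$ with value $\al'\in\Gamma\al$. By the condition on the first family of curves, $\rd\psi=0$ there. Equation \eqref{wm} then gives $L\Lb\psi=-f(\al')/s^2\ne0$. By the condition on the other two curves, $y_\pm''\ne0$, so the critical point is isolated. Now $y_\pm$ tends to a pole as $r\to0$, by Lemma~\ref{l:origin}, and to $\al$ as $r\to\infty$. It follows that the critical values of $y_\pm$ do not accumulate at any point of $\Gamma\al\setminus\{\al\}$. Since $\al$ is not a pole, only the identity of $\Gamma$ fixes it. Hence (1) and (2) hold for all $z\ne\al$ sufficiently close to $\al$.

It remains to arrange (3). Write $y=y_+$ and $w=\frac12s^{-1/2}\cosh r$. By \eqref{wm}, $\Xi'=wy'-s^{-3/2}f(y)$. Equivalently,
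\[
\tilde\Xi'=wy',\qquad\tilde\Xi(r):=\Xi(r)-\int_r^\infty s^{-3/2}f(y)\,dr'.
\]
For large $r$ we have $w'>0$, $f(y)>0$ and $0<\Xi-\tilde\Xi\le Ce^{-3r/2}$. By Lemma~\ref{l:osc} the set $\{\Xi>0\}$ has bounded components $(a,b)$, with $a$ arbitrarily large, on which $\tilde\Xi$ takes a positive value. As $\tilde\Xi<0$ at $a$ and $b$, its maximum over $[a,b]$ is attained at an interior point $r_*$. Integrating by parts,
\begin{align*}
y(r_*)-y(a)&\ge\int_a^{r_*}\frac{\Xi'}w\,dr=\frac{\Xi(r_*)}{w(r_*)}+\int_a^{r_*}\frac{w'}{w^2}\,\Xi\,dr>0,\\
y(r_*)-y(b)&=\frac{\tilde\Xi(r_*)-\tilde\Xi(b)}{w(b)}+\int_{r_*}^b\frac{w'}{w^2}\big(\tilde\Xi(r_*)-\tilde\Xi\big)\,dr>0 .
\end{align*}
So (3) holds on a slightly smaller closed interval, with $z$ the maximum of $y$. If $a$ is large, $z$ is close to $\al$. Finally $z\ne\al$, because the maximum is a critical point of $y$ at which $\rd\psi\ne0$.
\end{proof}

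\subsection{Perturbation of the target}

\begin{prop}\label{p:pert}
Let $\psi\in\A_n(g)$ satisfy the conclusions of Lemma~\ref{l:cone}. There is a neighborhood $\mathcal B$ of $\psi$ in $C^1_\loc(\R\times(0,\infty))$ such that every neighborhood of $g$ contains a target $\tilde g$ with $\A_n(\tilde g)\cap\mathcal B=\emptyset$.
\end{prop}

\begin{proof}
We only consider targets with $\|\tilde f-f\|_{C^7[-n,n]}\le1$.

\step{Step 1: The neighborhood $\mathcal B$.}
We claim that there are a neighborhood $\mathcal B$ and positive constants $c,d,r_0,R_0$, with $3d<r_0\le\frac1{4n}$, such that every $\tilde\psi\in\A_n(\tilde g)\cap\mathcal B$ has the following properties. Here $\Sigma:=\{||t|-r|\le3d\}$.
\begin{itemize}
\item[(a)] $\operatorname{dist}(\tilde\psi,\Gamma z)\ge c$ at the points of $\Sigma$ with $r\notin[r_0,R_0]$.
\item[(b)] $|(\rd_r+\operatorname{sgn}(t)\rd_t)\tilde\psi|\ge c$ at the points of $\Sigma$ where $\operatorname{dist}(\tilde\psi,\Gamma z\setminus\{z\})<c$.
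\item[(c)] For some $|u_1|\le d$ the maximum of $\tilde\psi(u_1+r,r)$ over $[r_-,r_+]$ equals $z$. It is attained at an interior point $r_1$, and $\tilde\psi_t(u_1+r_1,r_1)\ge c$.
\end{itemize}
For small $r$, property (a) follows from (1) and Lemma~\ref{l:origin} with $m=7$. For large $r$ it follows from (1) and \eqref{apriori}, once $\tilde\psi(0,R_0)$ is close to $\psi(0,R_0)$. This fixes $r_0$ and $R_0$. Property (b) follows from (2) by compactness, if $c$, $d$ and $\mathcal B$ are small.

For (c), note that $\psi_t=\frac12\Lb\psi>0$ at the maximum points in (3). So for small $d$ the function $u\mapsto\max_{[r_-,r_+]}\psi(u+r,r)$ is smaller than $z$ at $-d$ and larger than $z$ at $d$. Moreover, for $|u|\le d$ we have $\Lb\psi>0$ on these segments and $\psi<z$ at their ends. These strict inequalities persist in $\mathcal B$, and (c) follows from the intermediate value theorem.

\step{Step 2: The perturbation.}
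Let $m\ge7$ be odd. Let $0\le\beta\in C_c^\infty(0,1)$ have integral $1$, and set $\beta_\de=\de^{-1}\beta(\cdot/\de)$. Let $H_\de$ be the $(m+2)$-fold primitive of $\beta_\de$ that vanishes on $(-\infty,0]$. Fix a cutoff $\kappa$, equal to $1$ near $0$, such that the images of $z+\operatorname{supp}\kappa$ under $\Gamma$ are disjoint and contain no pole. Define
\[
h_\de(x):=\sum_{\gamma\in\Gamma}(\kappa H_\de)(\gamma x-z),\qquad g_\de:=g\sqrt{1+2\e h_\de/g^2}.
\]
The functions $h_\de$ are bounded in $C^{m+1}$ as $\de\to0$. Given a neighborhood of $g$, we can therefore fix $m$ and $\e>0$ such that it contains $g_\de$ for all small $\de$. The nonlinearity $f_\de=f+\e h_\de'$ is bounded in $C^m[-n,n]$, and on this interval
\begin{equation}\label{top}
f_\de^{(m+1)}(x)=\e\beta_\de(x-z)+\e\sum_{\gamma\ne\mathrm{id}}\pm\beta_\de(\gamma x-z)+O(1).
\end{equation}

Suppose that $\A_n(g_\de)\cap\mathcal B$ has an element. From now on $\psi$ denotes this element, $\phi$ and $\phi^0$ refer to it, and constants are independent of $\de$. We show that $\de$ cannot be small.

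Let $\theta(r)$ be smooth, zero for $r\le1$ and one for $r\ge2$. Set
\[
W:=\rd_t^{m+1}(\phi-\theta\phi^0),\qquad P:=\rd_t^2-\rd_r^2+\frac3{4r^2}.
\]
Differentiating \eqref{kg} and using \eqref{top}, we find on $\Sigma$
\begin{equation}\label{PW}
PW=-\e s^{-3/2}\psi_t^{m+1}\Big(\beta_\de(\psi-z)+\sum_{\gamma\ne\mathrm{id}}\pm\beta_\de(\gamma\psi-z)\Big)+Z,
\end{equation}
where
\begin{equation}\label{WZ}
|W|\le Cr^{-1/2}e^{-r},\qquad|Z|\le Cr^{-1}e^{-r}.
\end{equation}
For $r\ge r_0$ these bounds follow from Lemma~\ref{l:far}. For $r\le r_0$ we use Lemma~\ref{l:origin}, which gives the bound on $W$ directly. There $Z$ is the sum of
\[
\Big(\frac3{4r^2}-\frac14-\frac{f_\de'(\psi)-\frac14}{s^2}\Big)W=O(r^{-1/2})\,W
\]
and of $s^{-3/2}$ times products of $l\ge2$ time derivatives of $\psi$, with bounded coefficients. In each product one factor is bounded, and the others have order at most $\frac{m+1}2\le m-3$, so they are $O(r^{3/4})$. If $l=2$ the coefficient $f_\de''(\psi)$ is also $O(r^{3/4})$. So these terms are $O(1)$.

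\step{Step 3: The test function.}
Let $\tau=t-u_1$, $0<\eta\le1$ and $p=\eta-i\tau$. With the principal square root, define
\[
\chi:=r^{-1/2}\Big(\operatorname{Re}\big(1+r^2/p^2\big)^{-1/2}-1\Big)+r_0^{-2}r^{3/2}.
\]
The first term equals $-r^{1/2}\operatorname{Re}\int_0^\infty e^{-p\omega}J_1(\omega r)\,d\omega$, so $P\chi=0$. The principal root has positive real part. Hence
\begin{equation}\label{pos}
\chi\ge0\ \text{ for }r\ge r_0,\qquad\lim_{\eta\to0}\chi\ge\frac{\tau}{\sqrt{r(\tau^2-r^2)}}\ \text{ for }\tau>r\ge r_0 .
\end{equation}
Factoring $p^2+r^2=(p+ir)(p-ir)$ gives
\begin{equation}\label{chi}
\big|1+r^2/p^2\big|^{-1/2}\le\Big(1+\frac r{||\tau|-r|}\Big)^{1/2}.
\end{equation}
Also $|(1+r^2/p^2)^{-1/2}-1|\le Cr^2/\tau^2$ for $|\tau|\ge2r$. It follows that, uniformly in $\eta$,
\begin{equation}\label{chiint}
\int_{||\tau|-r|\le2d}|\chi|\,d\tau\le Cr^{1/2}(1+r).
\end{equation}

Let $\zeta_0\in C_c^\infty(-2d,2d)$ satisfy $0\le\zeta_0\le1$ and equal $1$ on $[-d,d]$. Let
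\[
\zeta:=1-\big(1-\zeta_0(\tau-r)\big)\big(1-\zeta_0(\tau+r)\big).
\]
This function is supported in $\Sigma$, and its derivatives are supported where $||\tau|-r|\ge d$. So $|P(\zeta\chi)|\le C(1+r)^2$, uniformly in $\eta$. We have
\[
\iint\zeta\chi\,PW\,dr\,dt=\iint W\,P(\zeta\chi)\,dr\,dt .
\]
Indeed, for fixed $\eta$ and $\de$, Lemmas~\ref{l:far} and~\ref{l:origin} hold with $m+1$ in place of $m$. Thus $W$ and $W_r$ decay exponentially as $r\to\infty$. As $r\to0$ we have $|W|+r|W_r|=O(r^{1/2})$ and $|\chi|+r|\chi_r|=O(r^{3/2})$. So there are no boundary terms.

By \eqref{WZ} and \eqref{chiint}, the right side and the contribution of $Z$ are $O(1)$. Consider the terms with $\gamma\ne\mathrm{id}$ in \eqref{PW}, for $\de<c/2$. By (a) they are supported in $r_0\le r\le R_0$. By (b) and the $C^1$ bound on $\psi$, each ray $|\tau|-r=\mathrm{const}$ in the support of $\zeta$ crosses their support a bounded number of times, transversally. So $\int\beta_\de(\gamma\psi-z)\,dr\le C$ along the ray. Since \eqref{chi} is integrable in $|\tau|-r$, these terms are $O(1)$ as well. We are left with
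\begin{equation}\label{key}
\iint\zeta\chi\,s^{-3/2}\beta_\de(\psi-z)\,\psi_t^{m+1}\,dr\,dt\le C .
\end{equation}

\step{Step 4: The contradiction.}
The integrand in \eqref{key} is nonnegative, by (a) and \eqref{pos}, and because $m+1$ is even. We may therefore let $\eta\to0$ by Fatou's lemma, and keep only a neighborhood of the point in (c).

By Lemma~\ref{l:far}, $\psi$ is bounded in $C^2$ there. So $\psi_t\ge c/2$ in a neighborhood of fixed size, and
\[
z-C(r-r_1)^2\le\psi(u_1+r,r)\le z\qquad(r_-\le r\le r_+).
\]
Fix $r\in[r_-,r_+]$ with $|r-r_1|\le c'$, for a small constant $c'$. As $\tau$ increases, $\psi$ passes through the whole interval $(z,z+\de)$ while $0\le\tau-r\le C((r-r_1)^2+\de)$. In this range $\zeta=1$. From \eqref{pos} and \eqref{key} we obtain
\[
\int_0^{c'}\frac{dx}{\sqrt{x^2+\de}}\le C .
\]
This fails for small $\de$.
\end{proof}

\subsection{The category argument}
The argument is the one behind Fort's theorem \cite{Fort} on semicontinuous set-valued maps.

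\begin{proof}[Proof of Proposition~\ref{p:rig}]
Let $\mathcal B_j$ be a countable family of closed sets which contains a neighborhood base at each point of the separable metrizable space $C^1_\loc(\R\times(0,\infty))$. Set
\[
\mathcal F_{n,j}:=\{g\in\G:\A_n(g)\cap\mathcal B_j\ne\emptyset\}.
\]
This set is closed. Indeed, let $g_i\to g$ in $C^\infty_\loc$ and $\psi_i\in\A_n(g_i)\cap\mathcal B_j$. By Lemma~\ref{l:far} a subsequence of $\psi_i$ converges in $C^\infty_\loc$. We may assume that the endpoints, the poles $\ell$ and the intervals $J$ converge. The far fields then converge boundedly for $r\ge r_0$, which preserves the spectral condition. So the limit lies in $\A_n(g)\cap\mathcal B_j$. Thus $\mathcal F_{n,j}$ is closed in $C^\infty_\loc$, and hence in the finer Whitney topology.

The boundary of a closed set is nowhere dense, so $\RR:=\G\setminus\bigcup_{n,j}\rd\mathcal F_{n,j}$ is residual. Suppose that $g$ has a nonstationary nonradiating solution $\psi$ with $f(\al)\ne0$. Replacing $\psi$ by $-\psi$, we may assume $f(\al)>0$. Apply Lemma~\ref{l:cone} and Proposition~\ref{p:pert}, and choose $j$ with $\psi\in\mathcal B_j\subset\mathcal B$. Then $g$ lies in $\mathcal F_{n,j}$ but not in its interior. Hence $g\notin\RR$.
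\end{proof}

\section{Bubbling and scattering}\label{s:scat}

For a stationary solution, $(sQ')^2-g^2(Q)$ is constant, and the constant is zero if the energy is finite. So the harmonic maps solve $sQ'=\pm g(Q)$, and there are at most two with a given endpoint. A harmonic map with $Q(0)=0$ solves $sQ'=g(Q)$ and is determined by its endpoint. It exists for all $\al$ in the noncompact case, and exactly for $|\al|<\pi$ in the compact case.

\subsection{Concentration at the origin}
We adapt Struwe's argument \cite{Str} to infinite time.

\begin{prop}\label{p:bubble}
Let $\psi$ be a finite energy solution on $[0,\infty)$ which satisfies \eqref{locconv} and does not bubble. Then $Q(0)=0$, $\psi(t)\to Q$ uniformly, and $\vec\psi(t)-(Q,0)\to0$ in $\HH_0(r\le R)$ for every $R$.
\end{prop}

\begin{proof}
By \eqref{locconv} and \eqref{apriori} it is enough to show that
\begin{equation}\label{noconc}
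\lim_{\de\to0}\limsup_{t\to\infty}\E_0^\de(\vec\psi(t))=0,
\end{equation}
because small energy on $[0,\de]$ controls both the $L^\infty$ norm and the $\HH_0$ norm there.

Let $\theta_\de(r)=1-\theta(r/\de)$, with $0\le\theta\le1$ as in Section~\ref{s:rig}. Integrate \eqref{mult} against $\theta_\de$ over $[t,t+1]$, with $A=1$ and with either $b=0$ or $b=f/2$. In both cases $|b|\le C|g|$. So the divergence terms contribute at most $C\de+C\int_t^{t+1}\E_\de^{2\de}$. By \eqref{locconv} this is at most $C\de$ for $t\ge T(\de)$.

The choice $b=0$, together with \eqref{locconv}, gives
\begin{equation}\label{kin}
\int_t^{t+1}k(t')\,dt'\to0,\qquad k(t):=\int_0^1\psi_t^2\,s\,dr .
\end{equation}
For $b=f/2$, the remaining terms in \eqref{mult} are bounded in absolute value by a multiple of the energy density. They are bounded below by a positive multiple of it where $|\psi|\le\e_0$, for some small $\e_0>0$. Let $S(t,\de)$ be the set of $t'\in[t,t+1]$ with $\sup_{r\le2\de}|\psi(t',r)|\ge\e_0$. We obtain $\int_t^{t+1}\E_0^\de\le C\de+C|S(t,\de)|$. The time derivative of the energy localized by $\theta_\de$ tends to zero, by \eqref{locconv}. Hence, for large $t$,
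\[
\E_0^\de(\vec\psi(t))\le C\de+C|S(t,\de)| .
\]

If \eqref{noconc} fails, then $|S(t_n,\de_n)|\ge c>0$ for some $t_n\to\infty$ and $\de_n\to0$. By \eqref{kin} and the weak type maximal inequality, there are $t_n'\in S(t_n,\de_n)$ such that
\[
\sup_{0<h\le1}\frac1h\int_{t_n'-h}^{t_n'+h}k(t)\,dt\to0 .
\]
Choose $\mu_n\le2\de_n$ with $|\psi(t_n',\mu_n)|=\e_0$. The functions $\psi(t_n'+\mu_nt,\mu_nr)$ are bounded in $C^{1/2}_\loc$, and their time derivatives tend to zero in $L^2_\loc$. A subsequence converges to a stationary finite energy solution $W$ of the Euclidean equation, with $|W(1)|=\e_0$. Since $\pm\e_0$ is not a pole, $W$ is not constant. So $\psi$ bubbles, contrary to the assumption.
\end{proof}

\subsection{Local energy decay}

\begin{lem}\label{l:convex}
If $Q(0)=0$ and $g'\ge0$ on the range of $Q$, then \eqref{spec} holds.
\end{lem}

\begin{proof}
Let $q=s^{-1}g'(Q)+\frac12(\coth r-1)$, so that $q\ge e^{-r}/(2s)$. From $sQ'=g(Q)$ we get $V_Q=q'+q^2+q$. The left side of \eqref{spec} therefore equals $\int|y'-qy|^2+q|y|^2$. Since $V_Q\ge0$ near $r=0$ and $|V_Q|\le Cs^{-2}$, we have $V_Q\ge-Cq$. So $\int|y'|^2$ is at most $1+C$ times the left side of \eqref{spec}.
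\end{proof}

\begin{lem}\label{l:res}
Suppose that $|V|\le C_0r^{-2}$, and that $V$ satisfies \eqref{spec} in place of $V_Q$, with $c_0\le1$. If $y\in H^1_0(0,\infty)$ solves $-y''+Vy-k^2y=F$ with $\operatorname{Im}k>0$, then
\[
\|y/r\|_{L^2(dr)}\le C(c_0,C_0)\|rF\|_{L^2(dr)} .
\]
\end{lem}

\begin{proof}
The statement is invariant under scaling, so we may assume $|k|^2=c_0/2$ and $\|rF\|=1$. Let $X=\|y/r\|$, $\nu=\operatorname{Im}k$ and $e^2=|y'|^2+|k|^2|y|^2$. Multiply the equation by $\bar k\bar y$, integrate and take imaginary parts. By \eqref{spec}, $\nu\int e^2\le CX$.

The functions $a_\pm=y'\pm iky$ satisfy $a_\pm'=\pm ika_\pm+Vy-F$. Hence $|e'|\le(\nu+Cr^{-2})e+|F|$. Since $\int_1^\infty|F|\le1$, we get $e(r)\le C(e(r')+1)$ for $1\le r\le r'\le r+1/\nu$. Averaging in $r'$ gives $\sup_{r\ge1}e^2\le C(1+X)$.

Now apply \eqref{spec} to the function equal to $y$ on $[0,1]$ and to $y(1)(2-r)_+$ afterwards. Using the equation on $[0,1]$,
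\[
c_0\int_0^1|y'|^2\le|k|^2\int_0^1|y|^2+Ce(1)^2+X .
\]
The first term on the right can be absorbed. By Hardy's inequality $X^2\le C(1+X)$.
\end{proof}

\begin{prop}\label{p:scat}
If $\psi$ satisfies the conclusion of Proposition~\ref{p:bubble} and $Q$ satisfies \eqref{spec}, then $\psi$ scatters to $Q$.
\end{prop}

\begin{proof}
In this proof $L^2$ refers to Lebesgue measure. Let $\Phi=s^{1/2}(\psi-Q)$ and $H_Q=-\rd_r^2+\frac14+V_Q$. The free equation corresponds to $H_0$, with $V_0=\frac34s^{-2}$, and the $\HH_0$ norm corresponds to the energy norm of $H_0$. For large $t$ the pair $\vec\Phi(t)$ is bounded in $H_0^1\times L^2$, and
\[
\Phi_{tt}+H_Q\Phi=F,\qquad|F|\le C\|\psi(t)-Q\|_{L^\infty}\,s^{-2}|\Phi| .
\]

By Lemma~\ref{l:res} and Stone's formula, the operator $B=r^{-1}H_Q^{-1/2}$ satisfies $\|B\,1_\Lambda(H_Q^{1/2})\|^2\le C|\Lambda|$ for all intervals $\Lambda$. By Kato's theorem \cite[Theorem 5.1]{Kato} this is equivalent to $\|Be^{itH_Q^{1/2}}h\|_{L^2_{t,r}}\le C\|h\|_{L^2}$. This controls the homogeneous evolution. For the Duhamel term we take the Laplace transform in time, and use Lemma~\ref{l:res} and Plancherel's theorem. Thus on $t\ge T$, for all $\eta>0$,
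\[
\|e^{-\eta(t-T)}\Phi/r\|_{L^2_{t,r}}\le C\|\vec\Phi(T)\|_{H^1\times L^2}+C\|e^{-\eta(t-T)}rF\|_{L^2_{t,r}} .
\]
The left side is finite by Hardy's inequality. For large $T$ it absorbs the last term. Letting $\eta\to0$ we get $\Phi/r\in L^2_{t,r}$.

Next multiply the equation by $a\Phi_r+\frac14a'\Phi$, where $a=r/(1+r)$. This produces the term $\frac14a'\Phi_t^2+\frac34a'\Phi_r^2$. All other terms are total derivatives, or are bounded by $Cr^{-2}\Phi^2+Cr^{-1}(1+r)^{-1}|\Phi\Phi_r|$. Hence
\begin{equation}\label{led}
\|\Phi/r\|_{L^2_{t,r}}+\|(1+r)^{-1}\rd\Phi\|_{L^2_{t,r}}\le C\sup_{t\ge T}\|\vec\Phi(t)\|_{H^1\times L^2}.
\end{equation}
The same proof applies to the free equation, and gives
\begin{equation}\label{free}
\|(1+r)^{-1}e^{\pm itH_0^{1/2}}h\|_{L^2_{t,r}}\le C\|h\|_{L^2}.
\end{equation}

With $\theta$ as before, $(\rd_t^2+H_0)(\theta\Phi)=\tilde F$, where
\[
\tilde F=\theta F+\theta(V_0-V_Q)\Phi-2\theta'\Phi_r-\theta''\Phi .
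\]
By \eqref{led}, $(1+r)\tilde F\in L^2_{t,r}$. By the dual of \eqref{free}, the integrals $\int_T^\infty e^{\pm itH_0^{1/2}}\tilde F\,dt$ converge in $L^2$. So $\theta\Phi$ is asymptotic to a free wave in the energy norm. Finally, $(1-\theta)\vec\Phi(t)\to0$ in this norm by assumption.
\end{proof}

\subsection{Conclusion of the proofs}
Let $\RR$ be the set from Proposition~\ref{p:rig}.

\begin{proof}[Proof of Theorem~\ref{t:gen}]
By Propositions~\ref{p:limit} and~\ref{p:rig}, every sequence $t_n\to\infty$ has a subsequence along which $\vec\psi(t_n)$ converges, in the sense of \eqref{locconv}, to a harmonic map with endpoint $\al$. There are at most two such maps, and the set of limit points of a continuous precompact trajectory is connected. This proves \eqref{locconv}. The other statements are Propositions~\ref{p:bubble} and~\ref{p:scat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
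The target is noncompact, so no solution bubbles and all solutions are global. By time reversal it suffices to consider $t\to\infty$. If $\al\ne0$, then $f(\al)\ne0$, and we apply Theorem~\ref{t:gen} and Lemma~\ref{l:convex}.

If $\al=0$ we use the Morawetz multiplier of \cite{LOS}, which is \eqref{mult} with $A=(1+\cosh r)^{-1}$ and $b=\psi/2$. The coefficient of $\psi_t^2$ vanishes, those of $\psi_r^2$ and $g^2$ are nonnegative, and the momentum is bounded by \eqref{apriori}. Hence $\iint s^{-1}\psi f(\psi)\,dr\,dt<\infty$. Since $zf(z)>0$ for $z\ne0$, every limit in Proposition~\ref{p:limit} is zero. So \eqref{locconv} holds with $Q=0$, and Propositions~\ref{p:bubble} and~\ref{p:scat} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sphere}]
In case (1), the inequality $\int|g(\psi)\psi_r|\,dr\le\E$ gives $\sup_{t,r}|\psi|<\pi$. A bubble joins two poles, so $\psi$ does not bubble in finite or infinite time, and Theorem~\ref{t:gen} applies. In case (2), a solution that never bubbles would be global. By Theorem~\ref{t:gen} it would converge to a harmonic map joining $0$ to $\al>\pi$, and there is no such map.
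\end{proof}

\end{document}
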